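# Meyer's Riesz transform inequality for all symmetric Markov semigroups with Γ₂ ≥ 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $e^{-tA}$ be a symmetric Markov semigroup on a measure space or a tracial von Neumann algebra, with carré du champ $\Gamma$. We prove that $\Gamma_2\ge0$ implies
$$\|A^{1/2}x\|_p\approx_p\max\{\|\Gamma(x)^{1/2}\|_p,\|\Gamma(x^*)^{1/2}\|_p\},\qquad 2\le p<\infty,$$
with constants depending only on $p$. No diffusion property, dilation or group structure is assumed. This solves Meyer's problem under the Bakry–Émery condition for jump processes and quantum Markov semigroups. The inequality "$\lesssim$" holds with no curvature assumption. We also treat negative curvature bounds and non-tracial states.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, for example $L_\infty(\Omega,\mu)$ with its integral. Write $L_p=L_p(\mathcal M,\tau)$, $\mathcal S=L_1\cap\mathcal M$, $|x|^2=x^*x$ and $p'=p/(p-1)$. The letter $C$ denotes absolute constants.

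A *symmetric Markov map* is a normal, unital, completely positive, trace-preserving map $\Phi$ with $\tau(\Phi(x)y)=\tau(x\Phi(y))$ on $\mathcal S$. A *symmetric Markov semigroup* $T_t=e^{-tA}$ is a weak\*-continuous semigroup of such maps. For an operator $H$ put
$$\Gamma_H(x,y)=\tfrac12\big(H(x^*)y+x^*H(y)-H(x^*y)\big),\qquad \Gamma_H(x)=\Gamma_H(x,x).$$
Let $\Gamma=\Gamma_A$ and $2\Gamma_2(x)=\Gamma(Ax,x)+\Gamma(x,Ax)-A\Gamma(x)$. *Meyer's problem* (see [JM, LXYZ]) asks when
$$\|A^{1/2}x\|_p\approx_p\max\{\|\Gamma(x)^{1/2}\|_p,\|\Gamma(x^*)^{1/2}\|_p\}.\tag{1.1}$$
We call "$\lesssim$" the *lower estimate*. We call "$\gtrsim$", which is the boundedness of the Riesz transform, the *upper estimate*.

### Previous results

**Diffusions.** Meyer [M] proved (1.1) for the Ornstein–Uhlenbeck semigroup, and Bakry [B] for commutative diffusions with $\Gamma_2\ge0$. Building on the obstacle method of Ouyang, Spector and Stockdale [OSS], Chen, Jiang, Li and Li [CJLL] proved the upper estimate for $p\le2$ on all complete manifolds. By duality this gives the lower estimate for $p\ge2$. Wang [Wa] obtained versions for graphs. Chen, Duong, Li and Yan [CDLY] proved the upper estimate for $p>2$ on manifolds with $|\nabla T_tf|^2\le C_0T_t|\nabla f|^2$.

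**General semigroups.** Junge and Mei [JM], extending Bakry's work, proved the lower estimate for $p\ge2$, assuming $\Gamma_2\ge0$ and a Markov dilation. The first arXiv version of [JM] announced an upper estimate under suitable assumptions, but the published paper proves only the lower one.

**Special models.** Beyond diffusions, the upper estimate for $p>2$ was known in models with additional structure. These include:

- cubes, fermions, deformed Fock spaces and products of abelian groups (Lust-Piquard [LP]);
- group von Neumann algebras (Junge, Mei and Parcet [JMP]);
- Schur multipliers (Arhancet and Kriegler [AK]);
- biased cubes (Lee, Xu, Youn and Zhang [LXYZ]).

To my knowledge, it was open whether $\Gamma_2\ge0$ alone suffices, even for finite Markov chains.

### Results

We use a formulation that needs no assumption on domains. Put $A_\varepsilon=(1-T_\varepsilon)/\varepsilon$, $\Gamma^\varepsilon=\Gamma_{A_\varepsilon}$ and
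$$[x]_p=\limsup_{\varepsilon\downarrow0}\max\{\|\Gamma^\varepsilon(x)^{1/2}\|_p,\|\Gamma^\varepsilon(x^*)^{1/2}\|_p\}.$$
If $p\ge2$, $x\in\operatorname{dom}_pA$ and $x^*x,xx^*\in\operatorname{dom}_{p/2}A$, then $[x]_p$ is exactly the right side of (1.1). For $\kappa\ge0$, the curvature condition is
$$\Gamma^\varepsilon(T_tx)\le e^{2\kappa t}\,T_t\Gamma^\varepsilon(x)\qquad(x\in\mathcal S,\ \varepsilon,t>0).\tag{BE$_\kappa$}$$

This is the usual condition $\Gamma_2\ge-\kappa\Gamma$, whose standard integrated form is $\Gamma(T_tx)\le e^{2\kappa t}T_t\Gamma(x)$. Indeed, suppose the latter holds on a $T$-invariant $*$-algebra in $\operatorname{dom}_1A\cap\operatorname{dom}_2A$ that is dense in $L_2$. Differentiating $s\mapsto T_{\varepsilon-s}|T_sx|^2$ gives
$$2\varepsilon\Gamma^\varepsilon(x)=|x-T_\varepsilon x|^2+2\int_0^\varepsilon T_{\varepsilon-s}\Gamma(T_sx)\,ds.$$
The Kadison–Schwarz inequality $|T_ty|^2\le T_t|y|^2$ and density then give (BE$_\kappa$). The converse follows by letting $\varepsilon\downarrow0$.

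**Theorem 1.** *Let $T_t$ be any symmetric Markov semigroup and $2\le p<\infty$. If $x\in L_p$ and $[x]_p<\infty$, then $x\in\operatorname{dom}_pA^{1/2}$ and*
$$\|A^{1/2}x\|_p\le Cp\,[x]_p.$$

**Theorem 2 (main theorem).** *Assume* (BE$_\kappa$). *For $2\le p<\infty$ and $x\in\operatorname{dom}_pA^{1/2}$,*
$$[x]_p\le Cp^7\,\|(2\kappa+A)^{1/2}x\|_p.\tag{1.2}$$
*In particular, $\Gamma_2\ge0$ implies (1.1) for all $2\le p<\infty$. If $\kappa=0$, Theorem 1 also holds for $1<p<2$ and $x\in L_p\cap\mathcal M$, with constant $C(p')^7$.*

Now let $\varphi$ be a faithful normal state on an arbitrary von Neumann algebra, with Haagerup density $D$. Let $T_t$ be a weak\*-continuous semigroup of normal unital completely positive maps that commute with the modular group and satisfy $\varphi(T_t(x)y)=\varphi(xT_t(y))$. It acts on the Haagerup spaces by $T_t(xD^{1/p})=T_t(x)D^{1/p}$ [HJX, §5]. Define $[x]_p$ as above.

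**Theorem 3.** *In this setting Theorem 1 holds. If $T_t\otimes\mathrm{id}$ satisfies* (BE$_\kappa$) *on $\mathcal M\otimes M_n$ for every $n$, then (1.2) holds.*

**Sharpness.** The upper estimate fails for $p<2$ on the cube (Lamberton's example, see [LP]). It fails for $p>2$ without some hypothesis on the semigroup [CD]. The Hilbert transform shows that the order $p$ in Theorem 1 is optimal.

The maximum in (1.1) is also needed. On $M_{n+1}$ let $Ae_{jk}=|a_j-a_k|^2e_{jk}$, where $a_0=0$ and $a_1,\dots,a_n$ are orthonormal. For $x=\sum_{j\ge1}e_{0j}$ we get $\|A^{1/2}x\|_p=\sqrt n$ but $\|\Gamma(x)^{1/2}\|_p=n^{1/p}$.

The power $p^7$ is not optimized. We do not treat the extra constant $C_0>1$ that [CDLY] allows on manifolds.

**Method.** Let $K_p$ be the norm of a regularized Riesz transform. A noncommutative obstacle problem bounds $K_r$ for $r\le2$. The main new step shows that $\Gamma_2\ge0$ and an identity between trilinear forms give
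$$K_p^2\lesssim_p1+K_pK_{(p/2)'}.$$
This plays the role of Cotlar's identity for the Hilbert transform. It replaces both the chain rule and the rotation argument of earlier proofs.

## 2. Reduction to a single Markov map

For a symmetric Markov map $\Phi$ put
$$N_p(x)=\max\{\|\Gamma_{1-\Phi}(x)^{1/2}\|_p,\|\Gamma_{1-\Phi}(x^*)^{1/2}\|_p\}.$$
For $0<\rho\le1$ consider the condition
$$\rho\,\Gamma_{1-\Phi}(\Phi x)\le\Phi\,\Gamma_{1-\Phi}(x)\qquad(x\in\mathcal S).\tag{C$_\rho$}$$
It implies the same condition for every smaller $\rho$. The operator $(1-\rho\Phi)^{1/2}$ is given by the binomial series and is norm continuous in $\rho\in(0,1]$.

**Theorem 4.**

(a) *For $2\le p<\infty$ and $x\in L_p$, $\ \|(1-\Phi)^{1/2}x\|_p\le CpN_p(x)$.*

(b) *Under* (C$_\rho$), *for $2\le p<\infty$ and $x\in L_p$, $\ \sqrt\rho\,N_p(x)\le Cp^7\|(1-\rho\Phi)^{1/2}x\|_p$.*

(c) *Under* (C$_1$), *for $1<p<2$ and $x\in L_p\cap\mathcal M$, $\ \|(1-\Phi)^{1/2}x\|_p\le C(p')^7N_p(x)$.*

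*Proof of Theorems 1 and 2.* We use Westphal's theorem [We]: if $e^{-tH}$ is a bounded strongly continuous semigroup on a Banach space and $x\in\operatorname{dom}H^{1/2}$, then
$$\varepsilon^{-1/2}(1-e^{-\varepsilon H})^{1/2}x\to H^{1/2}x\qquad(\varepsilon\downarrow0).$$

Take $\Phi=T_\varepsilon$. Then (BE$_\kappa$) gives (C$_\rho$) with $\rho=e^{-2\kappa\varepsilon}$. Divide (b) by $\sqrt\varepsilon$ and take $H=2\kappa+A$ to obtain (1.2).

For $y\in\operatorname{dom}_{p'}A^{1/2}$, part (a) gives
$$|\tau(x\,A^{1/2}y)|=\lim_{\varepsilon\downarrow0}|\tau((A_\varepsilon^{1/2}x)\,y)|\le Cp\,[x]_p\|y\|_{p'}.$$
The operator $A^{1/2}$ on $L_p$ is the adjoint of $A^{1/2}$ on $L_{p'}$, so Theorem 1 follows. For $p<2$, use (c) instead of (a). ∎

*Proof of Theorem 3.* By the preceding argument it suffices to prove (a) and (b) for $\Phi=T_\varepsilon$ on the Haagerup spaces. We use Haagerup's reduction [HJX, §§2–4].

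Let $G$ be the discrete group of dyadic rationals, acting by modular automorphisms. Let $\mathcal R=\mathcal M\rtimes G\subset\mathcal M\bar\otimes B(\ell_2G)$, with dual state $\hat\varphi$ of density $\hat D$. The reduction theorem provides positive invertible elements $d_n\in VN(G)$ with the following property. The centralizers $\mathcal R_n\supset VN(G)$ of $\varphi_n=\hat\varphi(d_n\,\cdot)$ increase and have weak\*-dense union in $\mathcal R$.

The map $\Phi\otimes\mathrm{id}$ restricts to a $VN(G)$-bimodule map $\hat\Phi$ on $\mathcal R$ that extends $\Phi$. It is $\hat\varphi$-symmetric and commutes with the modular group of $\hat\varphi$. By the bimodule property, the same holds with $\varphi_n$ in place of $\hat\varphi$. Hence $\hat\Phi$ restricts to a symmetric Markov map on the tracial algebra $(\mathcal R_n,\varphi_n)$. If (C$_\rho$) holds at all matrix levels, it passes to $\hat\Phi$ by bounded strong\* approximation.

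The maps $x\mapsto xd_n^{1/p}\hat D^{1/p}$ embed $L_p(\mathcal R_n,\varphi_n)$ isometrically in $L_p(\mathcal R)$. They respect products, adjoints and $\hat\Phi$, and their ranges have dense union. Both sides of (a) and (b) are $L_p$-continuous. So these inequalities hold on $L_p(\mathcal R)$, and in particular on its subspace $L_p(\mathcal M)$. ∎

## 3. The gradient

From now on fix $\Phi$ and $0<\rho<1$, and put
$$L=1-\rho\Phi,\qquad B=L^{1/2}.$$
Since $\|1-L\|\le\rho$ on every $L_p$, functions of $L$ are defined by their Taylor series at $1$.

We use Shlyakhtenko's $\mathcal M$-valued semicircular element with covariance $\Phi$ [Sh]. It is $s=\ell+\ell^*$, where $\ell$ is a creation operator on a Fock space and $\ell^*x\ell=\Phi(x)$ for $x\in\mathcal M$. The algebra $\mathcal N=W^*(\mathcal M,s)$ has a normal conditional expectation $E$ onto $\mathcal M$. It satisfies $E(sxs)=\Phi(x)$ and vanishes on words with an odd number of letters $s$.

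Because $\Phi$ is symmetric, $\tau\circ E$ is a normal semifinite faithful trace, again denoted by $\tau$. For infinite $\tau$ the construction is the same: the words $a_0sa_1\cdots sa_n$ with $a_i\in\mathcal S$ span a Hilbert algebra generating $\mathcal N$. The use of free semicircular elements to realize gradients and dilations is an idea of Junge–Ricard–Shlyakhtenko and of Dabrowski.

Define
$$\partial x=\tfrac{i}{\sqrt2}(sx-xs),\qquad \delta x=\sqrt\rho\,\partial x+\sqrt{\tfrac{1-\rho}2}\,x,\qquad R=\delta B^{-1}.$$
These maps commute with the adjoint and are bounded from $L_p(\mathcal M)$ to $L_p(\mathcal N)$. Thus $K_p=\|R\|_{p\to p}$ is finite. Expanding the products gives $E((\partial x)^*\partial y)=\Gamma_{1-\Phi}(x,y)$ and
$$E((\delta x)^*\delta y)=\rho\,\Gamma_{1-\Phi}(x,y)+\tfrac{1-\rho}2x^*y=\Gamma_L(x,y).\tag{3.1}$$
Since $\tau\circ L=(1-\rho)\tau$, it follows that
$$\tau(xLy)=\tau(\delta x\,\delta y)+\tau(E(\delta x)E(\delta y)).$$
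Therefore
$$K_2\le1,\qquad\|Bx\|_p\le2K_{p'}\|\delta x\|_p\quad(1<p<\infty).\tag{3.2}$$

Let $d_X(\lambda)=\tau(1_{(\lambda,\infty)}(|X|))$. We use the standard facts [FK] that $d_{X+Y}(\lambda+\mu)\le d_X(\lambda)+d_Y(\mu)$, and that $d_{Xe}(0),d_{eX}(0)\le\tau(e)$ for a projection $e$.

**Lemma 5.** *For $1\le p<\infty$ and $x\in L_p\cap\mathcal M$, $\ \|\partial x\|_p\le4N_p(x)$. For $p\ge2$ this extends to all $x\in L_p$.*

*Proof.* Let $Y=\sum a_isb_i$ be a finite sum with $a_i,b_i\in\mathcal M$. Then $Y=V+W^*$, where $V=\sum a_i\ell b_i$ and $W=\sum b_i^*\ell a_i^*$. We have $V^*V=E(Y^*Y)$ and $W^*W=E(YY^*)$, so
$$\|Y\|_\infty\le\|E(Y^*Y)\|_\infty^{1/2}+\|E(YY^*)\|_\infty^{1/2}.$$
Put $X=\partial x$, $e=1_{[0,\lambda^2]}(E(X^*X))$ and $e'=1_{[0,\lambda^2]}(E(XX^*))$. The bound above gives $\|e'Xe\|_\infty\le2\lambda$. Since $X=e'Xe+X(1-e)+(1-e')Xe$,
$$d_X(2\lambda)\le\tau(1-e)+\tau(1-e').$$
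Integration against $p\lambda^{p-1}d\lambda$ gives $\|X\|_p\le2^{1+1/p}N_p(x)$. For $p\ge2$ both sides are $L_p$-continuous. ∎

**Proposition 6.**

(i) *$K_r\le Cr'$ for $1<r\le2$.*

(ii) *Under* (C$_\rho$), *$K_p\le Cp^7$ for $2\le p<\infty$.*

*Proposition 6 implies Theorem 4.* By (3.2) and Lemma 5,
$$\|Bx\|_p\le2K_{p'}\big(4N_p(x)+\sqrt{1-\rho}\,\|x\|_p\big).$$
Letting $\rho\uparrow1$ gives (a) and (c). For $p\ge2$, (3.1) and the contractivity of $E$ on $L_{p/2}$ give
$$\sqrt\rho\,N_p(x)\le\|\delta x\|_p\le K_p\|Bx\|_p.$$
This is (b) for $\rho<1$. The case $\rho=1$ follows by a limit. ∎

## 4. Weak type (1,1): proof of Proposition 6(i)

We adapt the obstacle decomposition of [OSS], in the fixed-point form used for graphs in [Wa].

**Lemma 7.** *If $0\le f\in\mathcal S$ and $\lambda>0$, then $d_{Rf}(\lambda)\le3\|f\|_1/\lambda$.*

*Proof.* The binomial series gives $B=1-Q$, where $Q=\sum_{k\ge1}b_k\rho^k\Phi^k$ and $b_k>0$. Put $\sigma=1-\sqrt{1-\rho}<1$. Then $Q$ is positive, $\tau\circ Q=\sigma\tau$, and $\|Q\|\le\sigma$ on every $L_q$.

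The map $a\mapsto(a-\lambda)_+$ is an $L_2$-contraction on $\mathcal S_+$. To see this, write $a=u+\mu$ with $u=(a-\lambda)_+$ and $\mu=\min(a,\lambda)$, and likewise $a'=u'+\mu'$. Since $u\mu=\lambda u$ and $u'\mu'=\lambda u'$,
$$\tau\big((u-u')(\mu-\mu')\big)=\tau(u(\lambda-\mu'))+\tau(u'(\lambda-\mu))\ge0.$$
Hence $\|u-u'\|_2\le\|a-a'\|_2$.

It follows that $v\mapsto(Qv+f-\lambda)_+$ is a strict $L_2$-contraction of the $L_2$-closed set
$$\{v\in\mathcal S_+:\ \|v\|_q\le\|f\|_q/(1-\sigma)\text{ for }q=1,\infty\}$$
into itself. Let $u$ be its fixed point. Put $a=Qu+f$, $\mu=\min(a,\lambda)$ and $e=1_{(\lambda,\infty)}(a)$. Then
$$f=\mu+Bu,\qquad u=eue,\qquad\lambda e\le\mu\le\lambda,\qquad\tau(\mu)=\tau(f)-(1-\sigma)\tau(u)\le\|f\|_1.$$
So $\tau(e)\le\|f\|_1/\lambda$ and $\|\mu\|_2^2\le\lambda\|f\|_1$.

By the definition of $\delta$, $(1-e)(\delta u)(1-e)=0$. Thus $d_{\delta u}(0)\le2\tau(e)$. Since $Rf=R\mu+\delta u$ and $K_2\le1$,
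$$d_{Rf}(\lambda)\le\lambda^{-2}\|\mu\|_2^2+2\tau(e)\le3\|f\|_1/\lambda.\qquad∎$$

Splitting $f\in\mathcal S_+$ spectrally at height $\lambda$, we get
$$d_{Rf}(2\lambda)\le3\lambda^{-1}\tau(f1_{f>\lambda})+\lambda^{-2}\tau(f^21_{f\le\lambda}).$$
Hence, for $1<r<2$,
$$\|Rf\|_r^r\le2^rr\Big(\frac3{r-1}+\frac1{2-r}\Big)\|f\|_r^r.$$
Writing a general $f$ as a combination of four positive elements proves (i) for $r\le3/2$. Interpolation with $K_2\le1$ gives the remaining range. ∎

## 5. Trilinear multipliers

This section uses no curvature assumption. We write $\mathbf G$ for Euler's gamma function. The first lemma follows Stein's martingale method [St].

**Lemma 8.** *For $2\le p<\infty$, $p'\le q\le p$ and $\xi\in\mathbb R$,*
$$\|L^{i\xi}\|_{q\to q}\le Cp\,\exp\big(\tfrac\pi2(1-\tfrac1p)|\xi|\big).$$

*Proof.* Suppose first that $\tau$ is finite. We use two published results.

- *Rota dilation* ([AD, Theorem 6.6], [HM, §5]). Let $\Psi$ be a symmetric Markov map that is factorizable, meaning that $\Psi=\pi_1^*\pi_2$ for two trace-preserving unital embeddings into a finite von Neumann algebra. Then $\Psi^{2n}=\pi^*E_n\pi$ for $n\ge1$, where $\pi$ is another such embedding and $(E_n)$ is a decreasing sequence of trace-preserving conditional expectations.
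- *Martingale transforms* [Ra]. For $p\ge2$, finite sums satisfy $\|\sum a_n(E_n-E_{n+1})\|_{p\to p}\le Cp\sup|a_n|$.

Put $U_t=e^{-t(1-\Phi)}$ and $\Psi_\theta(x)=E(e^{i\theta s}xe^{-i\theta s})$. The map $\Psi_\theta$ is factorizable. It is symmetric because its adjoint is $\Psi_{-\theta}$, which equals $\Psi_\theta$ since $E$ vanishes on odd words. Taylor expansion gives
$$\Psi_\theta=1-\theta^2(1-\Phi)+O(\theta^3)$$
in operator norm on $L_p$. Hence $\Psi_\theta^{2\lfloor t/(2\theta^2)\rfloor}\to U_t$ as $\theta\to0$. The two results above therefore give
$$\Big\|\int_0^\infty a(t)(1-\Phi)U_t\,dt\Big\|_{p\to p}\le Cp\|a\|_\infty$$
for step functions $a$. By approximation this holds for all bounded integrable $a$. Now
$$\mathbf G(1-i\xi)L^{i\xi}=\int_0^\infty t^{-i\xi}Le^{-tL}dt=\int_0^\infty t^{-i\xi}e^{-(1-\rho)t}\big[(1-\rho)+\rho(1-\Phi)\big]U_{\rho t}\,dt,$$
and $|\mathbf G(1-i\xi)|\ge e^{-\pi|\xi|/2}$. Thus
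$$\|L^{i\xi}\|_{p\to p}\le Cp\,e^{\pi|\xi|/2}.\tag{5.1}$$

For infinite $\tau$, let $e$ be a projection of finite trace. Put $\Phi_e(x)=e\Phi(exe)e$ and $b=(e-\Phi_e(e))^{1/2}$. On $e\mathcal Me\oplus e\mathcal Me$, the map
$$(x,y)\mapsto(\Phi_ex+z,\ \Phi_ey+z),\qquad z=\tfrac12b(x+y)b,$$
is symmetric Markov. It sends $(x,-x)$ to $(\Phi_ex,-\Phi_ex)$. So (5.1) holds for $(1-\rho\Phi_e)^{i\xi}$ on $L_p(e\mathcal Me)$. As $e\uparrow1$, $\Phi_e\to\Phi$ strongly on $L_p$, and (5.1) passes to the limit through the power series.

Finally, $L^{i\xi}$ is unitary on $L_2$. Interpolate between $L_2$ and (5.1) on $L_{2p}$, with parameter $(p-2)/(p-1)\le1-1/p$. This proves the lemma for $q=p$. Duality and interpolation give the other $q$. ∎

Fix $p\ge4$ and put $r=(p/2)'\in[p',2]$. Let $\mathcal T$ be the Banach space of bounded trilinear forms on $L_p\times L_p\times L_r$. Let $L_j$ act on $\mathcal T$ by applying $L$ to the $j$-th argument. The $L_j$ commute, and $\|1-L_j\|\le\rho$.

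For $m$ holomorphic on the polydisc $\mathbb D=\{\lambda\in\mathbb C^3:|\lambda_j-1|<1\}$, define $m(\mathbf L)=m(L_1,L_2,L_3)$ by its Taylor series. The map $m\mapsto m(\mathbf L)$ is an algebra homomorphism, continuous for locally uniform convergence. For $\{i,j,k\}=\{1,2,3\}$ put
$$S=\lambda_1+\lambda_2+\lambda_3,\qquad h_{ij}=\frac{\sqrt{\lambda_i\lambda_j}}{\lambda_i+\lambda_j},\qquad g_{ijk}=\frac{\lambda_i\sqrt{\lambda_j\lambda_k}}{(\lambda_i+\lambda_j)S}.$$

**Lemma 9.** *All the operators $h_{ij}(\mathbf L)$ and $g_{ijk}(\mathbf L)$ have norm at most $Cp^6$ on $\mathcal T$.*

*Proof.* Lemma 8 gives the same bound in each of the three arguments, so it suffices to treat $h_{12}$ and $g_{123}$. For positive $\lambda_j$,
$$h_{12}=\int_{\mathbb R}\frac{\lambda_1^{i\xi}\lambda_2^{-i\xi}}{2\cosh\pi\xi}\,d\xi.$$
With $v=\lambda_2/\lambda_1$ and $z=\lambda_3/\lambda_1$, we have $g_{123}=\sqrt{vz}/((1+v)(1+v+z))$. Two beta integrals, first in $z$ and then in $v$, give
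$$F(\xi,\eta):=\int_0^\infty\!\!\int_0^\infty g_{123}\,v^{-i\xi}z^{-i\eta}\frac{dz}z\frac{dv}v=\frac{\mathbf G(\frac12-i\xi)\,\mathbf G(\frac12-i\eta)\,\mathbf G(1+i\xi+i\eta)}{\frac12+i\eta}.$$
By Stirling's formula,
$$|F(\xi,\eta)|\le C(1+|\xi+\eta|)^{1/2}e^{-\frac\pi2(|\xi|+|\eta|+|\xi+\eta|)}.$$
Mellin inversion gives
$$g_{123}=\frac1{4\pi^2}\iint F(\xi,\eta)\,\lambda_1^{-i(\xi+\eta)}\lambda_2^{i\xi}\lambda_3^{i\eta}\,d\xi\,d\eta.$$

On compact subsets of $\mathbb D$, $|\arg\lambda_j|$ stays away from $\pi/2$. So both representations converge locally uniformly and hold on $\mathbb D$ by analytic continuation. We may therefore substitute $\mathbf L$. Lemma 8 gives $\|h_{12}(\mathbf L)\|\le Cp^3$ and
$$\|g_{123}(\mathbf L)\|\le Cp^3\iint(1+|\xi+\eta|)^{1/2}e^{-\frac\pi{2p}(|\xi|+|\eta|)}d\xi\,d\eta\le Cp^6.\qquad∎$$

## 6. The Cotlar inequality: proof of Proposition 6(ii)

Keep $p\ge4$ and $r=(p/2)'$. Let $\Lambda(f_1,f_2,f_3)=\tau(f_1f_2f_3)$ and $\Lambda_m=m(\mathbf L)\Lambda$. For $\{i,j,k\}=\{1,2,3\}$ put
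$$\gamma_k=\lambda_i+\lambda_j-\lambda_k,\qquad c_k=\frac{\gamma_k}{2\sqrt{\lambda_i\lambda_j}}.$$
Formally, the $c_k$ are the cosines of the angles of a triangle with sides $\sqrt{\lambda_j}$.

By the symmetry of $L$ and (3.1),
$$\Lambda_{\gamma_3}(x,y,z)=2\tau(\Gamma_L(x^*,y)z)=2\tau(\delta x\,\delta y\,z).$$
Using also the cyclicity of the trace, we find
$$\Lambda_{c_3}=\tau(Rf_1\,Rf_2\,f_3),\qquad\Lambda_{c_1}=\tau(f_1\,Rf_2\,Rf_3),\qquad\Lambda_{c_2}=\tau(Rf_1\,f_2\,Rf_3).$$
Hölder's inequality in $\mathcal N$ gives
$$\|\Lambda\|\le1,\qquad\|\Lambda_{c_1}\|,\ \|\Lambda_{c_2}\|\le K_pK_r.\tag{6.1}$$
Define
$$w=\frac{\lambda_1+\lambda_2}{S}\,c_3.$$

### Step 1. Curvature gives $K_p^2\le50\|\Lambda_w\|$

Put $P=\rho\Phi=1-L$. By (3.1), (C$_\rho$) and Kadison–Schwarz, $\Gamma_L(Px)\le P\Gamma_L(x)$ for $x\in\mathcal S$. Since $\Gamma_L(x-Px)\ge0$,
$$\Gamma_L(Px,x)+\Gamma_L(x,Px)\le\Gamma_L(x)+P\Gamma_L(x).$$
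Equivalently,
$$L\Gamma_L(x)\le\Gamma_L(Lx,x)+\Gamma_L(x,Lx).\tag{6.2}$$

Let $f\in\mathcal S$, $u=B^{-1}f$ and $Z(t)=\Gamma_L(e^{-tL}u)$. Then (6.2) says $LZ(t)\le-Z'(t)$. The maps $e^{-tL}$ are positive and decay exponentially, so
$$0\le\Gamma_L(u)=-\int_0^\infty\frac d{dt}\big(e^{-tL}Z(t)\big)dt=\int_0^\infty e^{-tL}\big(LZ(t)-Z'(t)\big)dt\le-2\int_0^\infty e^{-tL}Z'(t)\,dt.$$
For $0\le y\in L_r$ we have
$$-\tau\big((e^{-tL}Z'(t))\,y\big)=\Lambda_{m_t}(f^*,f,y),\qquad m_t=(\lambda_1+\lambda_2)e^{-tS}c_3.$$
Since $\int_0^\infty m_t\,dt=w$ locally uniformly on $\mathbb D$,
$$\tau(\Gamma_L(u)y)\le2\Lambda_w(f^*,f,y).$$
Hence $\|\Gamma_L(u)\|_{p/2}\le2\|\Lambda_w\|\|f\|_p^2$, and the same bound holds for $u^*$. Lemma 5 and (3.1) give
$$\|Rf\|_p=\|\delta u\|_p\le5\max\{\|\Gamma_L(u)\|_{p/2},\|\Gamma_L(u^*)\|_{p/2}\}^{1/2}.$$
This proves Step 1.

### Step 2. $\|\Lambda_w\|\le Cp^6(1+K_pK_r)$

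We eliminate $c_3$ from $w$ by the identity
$$\boxed{\,w=(2h_{12}+g_{312}+g_{321})-(h_{13}+2g_{213}+g_{231})\,c_1-(h_{23}+2g_{123}+g_{132})\,c_2.\,}\tag{6.3}$$

To verify it, note that $\gamma_i+\gamma_j=2\lambda_k$. Hence
$$2\sqrt{\lambda_1\lambda_2}\,w=\frac{(\lambda_1+\lambda_2)\gamma_3}S=\frac{4\lambda_1\lambda_2}S-\frac{\lambda_1\gamma_1}S-\frac{\lambda_2\gamma_2}S.$$
Now use $\frac1S=\frac1{\lambda_i+\lambda_j}-\frac{\lambda_k}{(\lambda_i+\lambda_j)S}$ together with $\gamma_1+\gamma_2=2\lambda_3$. The first two fractions become
$$\frac{4\lambda_1\lambda_2}S=\frac{4\lambda_1\lambda_2}{\lambda_1+\lambda_2}-\frac{2\lambda_1\lambda_2(\gamma_1+\gamma_2)}{(\lambda_1+\lambda_2)S}=2\sqrt{\lambda_1\lambda_2}\,\big(2h_{12}-2g_{213}c_1-2g_{123}c_2\big),$$
$$\frac{\lambda_1\gamma_1}S=\frac{\lambda_1\gamma_1}{\lambda_1+\lambda_3}-\frac{\lambda_1\lambda_2(2\lambda_3-\gamma_2)}{(\lambda_1+\lambda_3)S}=2\sqrt{\lambda_1\lambda_2}\,\big(h_{13}c_1-g_{312}+g_{132}c_2\big).$$
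The third is the second with the indices $1$ and $2$ exchanged. This proves (6.3).

Since $\Lambda_{mc_j}=m(\mathbf L)\Lambda_{c_j}$, Step 2 follows from (6.3), Lemma 9 and (6.1).

### Conclusion

By Proposition 6(i), $K_r\le Cp$. Steps 1 and 2 therefore give
$$K_p^2\le Cp^6(1+pK_p).$$
Since $K_p$ is finite, $K_p\le Cp^7$ for $p\ge4$. For $2<p<4$, interpolate the linear map $R$ between $L_2$ and $L_4$. This proves Proposition 6, and with it Theorems 1–4. ∎

## 7. Examples

**Markov chains and graphs.** Let $q(x,y)$ be reversible jump rates on a countable set, with bounded total rate, and let $Af(x)=\sum_yq(x,y)(f(x)-f(y))$. If the chain satisfies $CD(0,\infty)$, that is $\Gamma_2\ge0$, then for $2\le p<\infty$
$$\frac1{Cp}\|A^{1/2}f\|_p\le\Big\|\Big(\sum_yq(\cdot,y)|f(y)-f(\cdot)|^2\Big)^{1/2}\Big\|_p\le Cp^7\|A^{1/2}f\|_p.$$
The constants do not depend on the degrees, the rates or the reversible measure. The left inequality holds without the curvature condition.

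For instance, every symmetric conjugation-invariant walk on a group has $\Gamma_2\ge0$, because its difference operators commute with $T_t$. This includes random transpositions on $S_n$.

**Products.** Let $A=\sum_{j=1}^na_j(1-E_j)$, where $a_j\ge0$ and the $E_j$ are commuting trace-preserving conditional expectations. Then
$$2\Gamma(x)=\sum_ja_j\big(|x-E_jx|^2+E_j|x-E_jx|^2\big).$$
Since $T_t$ commutes with each $E_j$, Kadison–Schwarz gives (BE$_0$). So (1.1) holds for $p\ge2$ on arbitrary products of probability spaces or tracial algebras. Two-point factors with $a_j=1$ give the Meyer inequality of [LXYZ].

**Non-tracial Fock models.** For the Ornstein–Uhlenbeck semigroups on the baby Fock and $q$-Araki–Woods algebras of [LXYZ], one has $T_\varepsilon=\mathcal E\alpha_\theta$ with $\cos\theta=e^{-\varepsilon}$. Here $\alpha_\theta$ is the rotation of the doubled algebra and $\mathcal E$ is the expectation onto the first copy. Thus
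$$2\varepsilon\Gamma^\varepsilon(x)=\mathcal E|\alpha_\theta x-x|^2.$$
The semigroup of the doubled algebra extends $T_t$ and commutes with $\mathcal E$ and $\alpha_\theta$. So (BE$_0$) holds at every matrix level, and Theorem 3 gives Meyer's inequality for the carré du champ of these algebras.

## References

[AD] C. Anantharaman-Delaroche, On ergodic theorems for free group actions on noncommutative spaces, *Probab. Theory Related Fields* 135 (2006).

[AK] C. Arhancet, C. Kriegler, *Riesz Transforms, Hodge–Dirac Operators and Functional Calculus for Multipliers*, Lecture Notes in Math. 2304 (2022).

[B] D. Bakry, Transformations de Riesz pour les semi-groupes symétriques, *Sém. Probab. XIX* (1985); Étude des transformations de Riesz dans les variétés riemanniennes à courbure de Ricci minorée, *Sém. Probab. XXI* (1987).

[CD] T. Coulhon, X. T. Duong, Riesz transforms for $1\le p\le2$, *Trans. Amer. Math. Soc.* 351 (1999).

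[CDLY] P. Chen, X. T. Duong, J. Li, L. Yan, Riesz transforms on complete Riemannian manifolds for $p>2$, arXiv:2611.35488.

[CJLL] Chen, Jiang, B. Li, H.-Q. Li, The Coulhon–Duong conjecture for the Riesz transform on complete Riemannian manifolds, arXiv:2609.23503.

[FK] T. Fack, H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, *Pacific J. Math.* 123 (1986).

[HJX] U. Haagerup, M. Junge, Q. Xu, A reduction method for noncommutative $L_p$-spaces and applications, *Trans. Amer. Math. Soc.* 362 (2010).

[HM] U. Haagerup, M. Musat, Factorization and dilation problems for completely positive maps on von Neumann algebras, *Comm. Math. Phys.* 303 (2011).

[JM] M. Junge, T. Mei, Noncommutative Riesz transforms – a probabilistic approach, *Amer. J. Math.* 132 (2010); arXiv:0801.1873.

[JMP] M. Junge, T. Mei, J. Parcet, Noncommutative Riesz transforms – dimension free bounds and Fourier multipliers, *J. Eur. Math. Soc.* 20 (2018).

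[LP] F. Lust-Piquard, Riesz transforms associated with the number operator on the Walsh system and the fermions, *J. Funct. Anal.* 155 (1998); see also *Comm. Math. Phys.* 205 (1999) and *Adv. Math.* 185 (2004).

[LXYZ] H. H. Lee, Z. Xu, S.-G. Youn, H. Zhang, Dimension-free Riesz transform estimates on biased hypercubes via non-tracial baby Fock models, arXiv preprint, September 2026.

[M] P.-A. Meyer, Transformations de Riesz pour les lois gaussiennes, *Sém. Probab. XVIII* (1984).

[OSS] Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type (1,1) bound for the vector Riesz transform on $\mathbb R^n$, arXiv:2608.18068.

[Ra] N. Randrianantoanina, Non-commutative martingale transforms, *J. Funct. Anal.* 194 (2002).

[Sh] D. Shlyakhtenko, $A$-valued semicircular systems, *J. Funct. Anal.* 166 (1999).

[St] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton (1970).

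[Wa] Z. Wang, Endpoint Riesz transforms on normalized graphs, arXiv:2609.28531.

[We] U. Westphal, An approach to fractional powers of operators via fractional differences, *Proc. London Math. Soc.* 29 (1974).
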